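\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\bs}{\backslash}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Franke's theorem for covering groups}
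\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite central cover of the adele group of a connected reductive group over a number field.
We prove that every automorphic form on $G$ is a finite sum of Laurent coefficients of Eisenstein series induced from cusp forms, and we determine the graded pieces of Franke's filtration.
For linear groups these are theorems of Franke.
Our proof works with constant terms and Green's identity.
Unlike Franke's proof, it uses neither Langlands' construction of the residual spectrum nor the spectral decomposition.
\end{abstract}

\maketitle

\section{Introduction}

Eisenstein series on a general reductive group were continued meromorphically by Langlands \cite{La}.
He also showed that the square-integrable automorphic forms are iterated residues of Eisenstein series induced from cusp forms.
M\oe glin and Waldspurger \cite{MW} developed this theory for finite central covers of adele groups, which carry the forms of half-integral weight, the higher theta functions and many noncongruence forms.
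A basic question is whether cuspidal Eisenstein series account for \emph{all} automorphic forms.
Over function fields they do, by \cite[Appendix II]{MW}.
Over number fields, Franke proved this for linear groups \cite[p.~236, Corollary 1]{Fr} (see also \cite{Wa}).
His proof is an analysis in weighted $L^2$-spaces, and it rests on the residue calculus of \cite[Chapter 7]{La}.
To our knowledge, the case of covering groups over number fields has remained open.
Recently, Hegde \cite{He} proposed that Franke's theorem should be independent of the residue calculus, and confirmed this for spherical forms on $\mathrm{SL}_2(\bbZ)$.
Here we prove the theorem for every covering group over a number field.
From the theory of Eisenstein series we use only Chapters I--IV of \cite{MW}.
So we also obtain a proof of the kind proposed in \cite{He} for all reductive groups.

Let $\bfG$ be a connected reductive group over a number field $F$ with adele ring $\bbA$.
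A \emph{covering group} is a topological central extension $G$ of $\bfG(\bbA)$ by a finite group, together with a splitting over $\bfG(F)$.
Examples are $\bfG(\bbA)$ itself, the metaplectic groups and the Brylinski--Deligne covers.
Let $Q$ be a standard parabolic subgroup, possibly $G$, and let $E(f,\lambda)$ be the Eisenstein series attached to a cuspidal section $f$ on $Q$.
Near any point $\lambda_0$ there is a polynomial $q\neq0$ such that $q(\lambda)E(f,\lambda)$ is holomorphic.
We call the Taylor coefficients of this product at $\lambda_0$ \emph{Laurent coefficients} of $E(f,\lambda)$.

\begin{thm}\label{intro_main}
Every automorphic form on a covering group $G$ is a finite sum of Laurent coefficients of Eisenstein series induced from cusp forms.
\end{thm}

The proof describes the whole space of automorphic forms by means of constant terms.
Let $\calA$ be the space of automorphic forms invariant under the connected split component $A_G$ of the center.
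For $\varphi\in\calA$, let $\varphi_P[\nu]$ be the part of the constant term along $P$ whose normalized exponents have real part $\nu\in\fraka_P$.
A dominant vector $\nu$ determines a standard parabolic subgroup $P(\nu)$.
Let $r(\varphi)$ be the largest length of a dominant $\nu$ with $\varphi_{P(\nu)}[\nu]\neq0$.
This defines subspaces $\calA^{\le r}$ and $\calA^{<r}$, and $\calT=\calA^{\le0}$ is the space of tempered forms.
We write $\calT_P$ for the analogous space attached to $P$.

\begin{thm}[non-tempered case]\label{intro_nt}
For $r>0$, the map $\varphi\mapsto(\varphi_{P(\nu)}[\nu])_\nu$ induces an isomorphism
\[
\calA^{\le r}/\calA^{<r}\cong\bigoplus_{\nu\ \mathrm{dominant},\ |\nu|=r}e^{\la\nu,H(\cdot)\ra}\,\calT_{P(\nu)}.
\]
\end{thm}

Next, let $\calT^d$ consist of the tempered forms with $\varphi_P[0]=0$ whenever $\dim\fraka_P>d$.
Then $\calT^0$ is the space of square-integrable automorphic forms.
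Let $\calC_P$ be the tensor product of the space of square-integrable sections on $P$ with the space of exponential polynomials on $\fraka_P$ having imaginary exponents.
The Weyl sets act on the sum of these spaces through the intertwining operators.

\begin{thm}[tempered case]\label{intro_t}
For $d\ge1$, the map $\varphi\mapsto(\varphi_P[0])_P$ induces an isomorphism
\[
\calT^d/\calT^{d-1}\cong\Bigl(\bigoplus_{\dim\fraka_P=d}\calC_P\Bigr)^W.
\]
\end{thm}

This leaves the square-integrable forms.
For them Theorem \ref{intro_main} is known from the residue calculus \cite[Chapter V]{MW}, but we deduce it from the two theorems above and Green's identity.

Theorem \ref{intro_main} also has a consequence for linear Lie groups, since Franke's theorem concerns congruence subgroups only.
It applies, for example, to all subgroups of finite index in $\mathrm{SL}_n(\bbZ[\sqrt{-1}])$ with $n\ge3$.

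\begin{cor}\label{intro_cor}
Suppose that $\bfG$ is simply connected, absolutely almost simple and isotropic over $F$, and that $G_\infty=\bfG(F\otimes_\bbQ\bbR)$ has real rank at least two.
Let $\Gamma\subset\bfG(F)$ be any arithmetic subgroup.
Then every automorphic form on $\Gamma\bs G_\infty$ is a finite sum of Laurent coefficients of cuspidal Eisenstein series for $\Gamma$.
\end{cor}

For linear groups, the two filtrations and their graded pieces are due to Franke \cite[\S6]{Fr}.
So is the method, used for Theorem \ref{intro_nt}, of subtracting the constant Laurent coefficient of an Eisenstein series.
The use of Green's identity to cut the space of constant terms in half goes back to Maass \cite{Ma} and Harish-Chandra \cite{HC}, and it is the basis of \cite{He}.
Bernstein--Lapid \cite{BL} and Delorme \cite{De} have freed the meromorphic continuation and the spectral decomposition from the residue calculus, but they do not express general forms by cuspidal Eisenstein series.
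Our main tool is a Green's identity in arbitrary rank (Proposition \ref{green}).
It replaces both Franke's weighted spaces and Langlands' contour shifts.

\section{The space of automorphic forms on a covering group}

This section collects the basic estimates for automorphic forms and proves Green's identity.

\subsection{Notation}

We follow \cite[I.1]{MW}.
Fix a minimal parabolic $F$-subgroup $P_0$ and a Levi factor.
All parabolic subgroups are standard.
For $P=MU=M_PU_P$, the letter $M$ denotes the inverse image in $G$ of the adelic Levi subgroup, which is again a covering group.
The letter $U$ denotes the canonical lift of the adelic unipotent radical.
The connected split component lifts to a central subgroup $A_P$ of $M$, with Lie algebra $\fraka_P$.

Let $\frakg$ be the Lie algebra of $\bfG(F\otimes\bbR)$, with the trace form $\la\ ,\ \ra$ of a faithful $\bbQ$-rational representation of $\mathrm{Res}_{F/\bbQ}\bfG$.
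We extend this form $\bbC$-bilinearly.
Let $\calZ$ be the center of the enveloping algebra and $\Omega\in\calZ$ the Casimir element.
Fix a maximal compact subgroup $K$ in good position whose Lie algebra is orthogonal to $\fraka_0=\fraka_{P_0}$.
Let $H\colon G\to\fraka_0$ be the Iwasawa projection.

The group $G$ is the direct product of $A_G$ and a subgroup.
Hence automorphic forms on $G$ are sums of products of exponential polynomials on $\fraka_G$ and $A_G$-invariant forms, and the same holds for the span of the Laurent coefficients.
So from now on all functions are $A_G$-invariant, and each $\fraka_P$ is replaced by the orthogonal complement of $\fraka_G$ in it.
Put $[G]=A_GG(F)\bs G$.

We identify $\fraka_0$ with its dual.
For $\mu\in\fraka_0$, let $\mu_P$ be the orthogonal projection to $\fraka_P$, and put $\mu^P=\mu-\mu_P$.
Let $W$ be the Weyl group, $\rho$ half the sum of the positive roots, $\Delta$ the set of simple roots and $\Delta^P$ the set of simple roots of $M_P$.
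Write $\mu=\sum_{\alpha\in\Delta}\mu_\alpha\alpha$, so that $(\mu_P)_\alpha=\mu_\alpha$ for $\alpha\notin\Delta^P$.
The relations $\mu\le\mu'$ and $\mu<\mu'$ mean that the inequality holds in every coordinate.

If $\nu$ is dominant, then $w\nu\le\nu$ for all $w\in W$, and $P(\nu)$ is defined by $\Delta^{P(\nu)}=\Delta\cap\nu^\perp$.
Let $P_\alpha$ be the maximal parabolic subgroup with $\Delta^{P_\alpha}=\Delta\setminus\{\alpha\}$, and let $e_\alpha$ be the dominant unit vector in $\fraka_{P_\alpha}$.
Then $\la\mu,e_\alpha\ra$ is a fixed positive multiple of $\mu_\alpha$.
Put $h_\alpha(g)=\la e_\alpha,H(g)\ra$.

\begin{lem}\label{cone}
Let $y$ be strictly dominant.
\begin{enumerate}
\item We have $y>0$, and $(y^P)_\beta>0$ for $\beta\in\Delta^P$.
\item Let $\mu\in\fraka_P$. If $\mu_\alpha\le0$ (resp.~$\mu_\alpha<y_\alpha$) for all $\alpha\notin\Delta^P$, then $\mu\le0$ (resp.~$\mu<y$).
\end{enumerate}
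\end{lem}

\begin{proof}
A dominant (resp.~strictly dominant) vector in a root system has non-negative (resp.~positive) coordinates.
Applied to $G$ and to $M_P$, this gives (1).
For (2), put $x=-\mu$ (resp.~$x=y-\mu$).
Distinct simple roots have non-positive inner product.
Hence $\sum_{\beta\in\Delta^P}x_\beta\beta$ is dominant (resp.~strictly dominant) for $M_P$, and the same fact applies.
\end{proof}

\subsection{Exponents and growth}

Let $\calA_P$ be the space of automorphic forms on $A_GUM(F)\bs G$.
These are the smooth, $K$-finite, $\calZ$-finite functions of moderate growth \cite[I.2.17]{MW}.
Thus $\calA=\calA_G$.
Let $\calA_P^0$ be the subspace defined by $\psi(ag)=e^{\la\rho,H(a)\ra}\psi(g)$ for $a\in A_P$.
For $z\in\fraka_{P,\bbC}$, put $\psi_z=e^{\la z,H(\cdot)\ra}\psi$.
For $k\in K$, the function $\psi^k(m)=e^{-\la\rho_P,H(m)\ra}\psi(mk)$ is an automorphic form on $M$.

Let $\varphi\in\calA_P$ and $Q\subset P$.
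By \cite[I.3.2]{MW}, the constant term $\varphi_Q$ is a finite sum of functions $p(H(\cdot)_Q)\psi_\lambda$, where $p$ is a polynomial, $\lambda\in\fraka_{Q,\bbC}$ and $\psi\in\calA_Q^0$.
Let $\varphi_Q[\mu]$ be the sum of the terms with $\re\lambda=\mu$.
We call $(Q,\mu)$ an \emph{exponent} of $\varphi$ if $\varphi_Q[\mu]\ne0$.
For $Q\subset R\subset P$ we have
\[
(\varphi_R[\nu])_Q=\sum_{\mu_R=\nu}\varphi_Q[\mu].
\]
In particular, if $(Q,\mu)$ is an exponent, then so is $(R,\mu_R)$.
Right derivatives create no new exponents.
The forms with a given generalized infinitesimal character have only finitely many exponents altogether.

\begin{dfn}
Let $\calT_P$ be the space of $\varphi\in\calA_P$ whose exponents $(Q,\mu)$ all satisfy $\mu_P=0$ and $\mu\le0$.
Let $\calA_P^2$ be the space of $\psi\in\calA_P^0$ whose exponents $(Q,\mu)$ all satisfy $\mu_\alpha<0$ for $\alpha\in\Delta^P\setminus\Delta^Q$.
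\end{dfn}

We have $\calA_P^2\subset\calT_P$ by Lemma \ref{cone}.
By Langlands' criterion \cite[I.4.11]{MW}, $\calA_P^2$ is the space of square-integrable forms in $\calA_P^0$.
We normalize its inner product by
\[
\int_{A_GP(F)\bs G}u(H(g)_P)\psi(g)\overline{\psi'(g)}\,dg=(\psi,\psi')\int_{\fraka_P}u(X)\,dX,\qquad u\in C_c(\fraka_P).
\]
The $(\frakg,K)$-module $\calA_P^2$ is unitary.
Hence $\calZ$ acts semisimply on it, and $\Omega$ is symmetric.
By Harish-Chandra's finiteness theorem, the summands with given $K$-type and infinitesimal character are finite-dimensional.
For $\psi\in\calA_P^0$ and an exponential polynomial $u$ on $\fraka_P$, we have
\begin{equation}\label{casimir}
\Omega(u\psi)=(\nabla^2u)\psi+u\,\Omega\psi .
\end{equation}
Here $u$ is evaluated at $H(\cdot)_P$, and $\nabla^2$ is the Euclidean Laplacian.

For $\varphi\in\calA$, let $s_\alpha(\varphi)$ be the largest $\mu_\alpha$ among the exponents $(P_\alpha,\mu)$, or $-\infty$ if $\varphi_{P_\alpha}=0$.
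Every exponent $(Q,\mu)$ satisfies $\mu_\alpha\le s_\alpha(\varphi)$ for $\alpha\notin\Delta^Q$.
So $\calT=\calT_G$ is defined by the conditions $s_\alpha\le0$, and $\calA^2=\calA_G^2$ by the conditions $s_\alpha<0$.
For strictly dominant $y$, put
\[
\calA(y)=\{\varphi\in\calA\mid s_\alpha(\varphi)<y_\alpha\text{ for all }\alpha\in\Delta\}.
\]
These spaces contain $\calT$, and their union is $\calA$.

Let $\frakS^P$ be a Siegel set for $P$, on which $\la\alpha,H(g)\ra$ is bounded below for $\alpha\in\Delta^P$.
We use the same compact set and the same lower bound for all $P$, and put $\frakS=\frakS^G$.
The Haar measure on these sets has density $\ll e^{-2\la\rho,H\ra}$ in the variable $H=H(g)$.
We need three standard estimates.

First, for $\varphi\in\calA_P$ there is $N$ such that, for every $m>0$,
\begin{equation}\label{bound}
|\varphi(g)|\ll(1+|H|)^N\sum_{(Q,\mu)}e^{\la\rho+\mu-m\rho^Q,H\ra},\qquad g\in\frakS^P.
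\end{equation}
The sum runs over the exponents of $\varphi$ \cite[I.4.1]{MW}.
Second, for $\varphi\in\calA$ there is $N$ such that, for every $m>0$,
\begin{equation}\label{approx}
|\varphi(g)-\varphi_{P_\alpha}(g)|\ll e^{N|H|-m\la\alpha,H\ra},\qquad g\in\frakS
\end{equation}
\cite[I.2.10]{MW}.
Third, $h_\beta(wu)$ is bounded above for $u\in U_{P_0}$.
Hence there is $C$ with
\begin{equation}\label{bruhat}
h_\beta(\gamma g)\le\la e_\beta,wH(g)\ra+C,\qquad g\in G,\quad\gamma\in P_0(F)wP_0(F).
\end{equation}

\subsection{Green's identity}\label{sec_green}

Assume that $\Delta\ne\emptyset$, and let $V$ be the orthogonal sum $\bigoplus_{\alpha}\calA^2_{P_\alpha}$.
We identify a $V$-valued exponential polynomial $c=(c_\alpha)$ on $\bbR$ with the family of functions $g\mapsto c_\alpha(h_\alpha(g))(g)$.
Define the Wronskian by
\[
\omega(c,c')=(\dot c(t),c'(t))-(c(t),\dot c'(t)),
\]
where the dot denotes $d/dt$.

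\begin{prop}\label{green}
Let $\varphi,\varphi'\in\calA$.
\begin{enumerate}
\item If $s_\alpha(\varphi)+s_\alpha(\varphi')<0$ for all $\alpha$, then $(\varphi,\varphi')=\int_{[G]}\varphi\overline{\varphi'}$ converges absolutely, and $(\Omega\varphi,\varphi')=(\varphi,\Omega\varphi')$.
\item Let $y\in\fraka_0$ satisfy $s_\alpha(\varphi)\le y_\alpha$ and $s_\alpha(\varphi')\le-y_\alpha$ for all $\alpha$. Assume the following.
\begin{itemize}
\item Each exponent $(Q,\mu)$ of $\varphi$ has $\mu_\alpha=y_\alpha$ for at most one $\alpha\notin\Delta^Q$.
\item The families $\Phi_\alpha=\varphi_{P_\alpha}[y_{P_\alpha}]$ and $\Phi'_\alpha=\varphi'_{P_\alpha}[-y_{P_\alpha}]$ are given by $V$-valued functions $c$ and $c'$, and $\omega(c,c')$ is constant.
\item The function $\Omega\varphi\cdot\overline{\varphi'}-\varphi\cdot\overline{\Omega\varphi'}$ is integrable on $[G]$.
\end{itemize}
Then
\[
\int_{[G]}\bigl(\Omega\varphi\cdot\overline{\varphi'}-\varphi\cdot\overline{\Omega\varphi'}\bigr)\,dg=\omega(c,c').
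\]
\end{enumerate}
\end{prop}

\begin{proof}
In case (1), we take $m$ large in (\ref{bound}).
Then all products of derivatives of $\varphi$ and $\varphi'$ are $\ll e^{2\la\rho,H\ra-\delta|H|}$ on $\frakS$ for some $\delta>0$, and we may integrate by parts.

Consider (2).
Let $(Q,\mu)$ and $(Q',\mu')$ be exponents of $\varphi$ and $\varphi'$.
For large $m$, the vector $\mu-m\rho^Q+\mu'-m\rho^{Q'}$ is $\le0$ and has at most one vanishing coordinate.
For exponents of $\Phi_\alpha$ and $\Phi'_\alpha$, its $\alpha$-coordinate vanishes.
Put
\[
b_\alpha(H)=(1+|H|)^N\exp\Bigl(-\delta\sum_{\beta\ne\alpha}\la\beta,H\ra\Bigr).
\]
For suitable $N$ and $\delta>0$, (\ref{bound}) gives
\begin{equation}\label{product}
|\varphi\varphi'|\ll e^{2\la\rho,H\ra}\sum_\alpha b_\alpha(H)\ \text{ on }\frakS,\qquad
|\Phi_\alpha\Phi'_\alpha|\ll e^{2\la\rho,H\ra}b_\alpha(H)\ \text{ on }\frakS^{P_\alpha}.
\end{equation}
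The same bounds hold if the factors are replaced by right derivatives.

Define a height function on $[G]$ by
\[
h(g)=\sup\{h_\beta(\gamma g)\mid\beta\in\Delta,\ \gamma\in G(F)\}.
\]
It is finite by (\ref{bruhat}) and right $K$-invariant, and it grows at least linearly in $|H|$ on $\frakS$.
The first right derivatives of the $h_\beta$ are bounded, so $h$ is Lipschitz.
Let $X_i$ be an orthonormal basis of the orthogonal complement of $\mathrm{Lie}(K)$ in $\frakg$, and put
\[
J=\sum_i(X_ih)\bigl(X_i\varphi\cdot\overline{\varphi'}-\varphi\cdot\overline{X_i\varphi'}\bigr).
\]
For $\varepsilon>0$, (\ref{product}) allows integration by parts, and we obtain
\begin{equation}\label{parts}
\int_{[G]}e^{-\varepsilon h}\bigl(\Omega\varphi\cdot\overline{\varphi'}-\varphi\cdot\overline{\Omega\varphi'}\bigr)\,dg=\varepsilon\int_{[G]}e^{-\varepsilon h}J\,dg .
\end{equation}

We localize the right side near the rays $\bbR_{>0}e_\alpha$. Put
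\[
\frakS_\alpha=\{g\in\frakS^{P_\alpha}\mid h_\alpha(g)>T,\ \la\beta,H(g)\ra<\theta h_\alpha(g)\text{ for all }\beta\ne\alpha\}.
\]
If $\theta>0$ is small and $T$ is large, then $H(g)/h_\alpha(g)$ is as close to $e_\alpha$ as we wish on $\frakS_\alpha$.
So we may assume that $\frakS_\alpha\subset\frakS$ and that $\la\alpha,H\ra\gg|H|$ on $\frakS_\alpha$.
We have $\la e_\beta,we_\alpha\ra<1$ unless $\beta=\alpha$ and $w$ lies in the Weyl group of $M_{P_\alpha}$.
By (\ref{bruhat}), we may therefore also assume that, for $g\in\frakS_\alpha$,
\[
h_\beta(\gamma g)\le h_\alpha(g)-1\qquad\text{unless $\beta=\alpha$ and $\gamma\in P_\alpha(F)$}.
\]
Let $Y_\alpha$ be the image of $\frakS_\alpha$ in $A_GP_\alpha(F)\bs G$.
The last inequality shows that $\coprod_\alpha Y_\alpha\to[G]$ is injective, and that $h=h_\alpha$ on a neighborhood of $\frakS_\alpha$.

Define $J_\alpha$ in the same way as $J$, with $(h_\alpha,\Phi_\alpha,\Phi'_\alpha)$ in place of $(h,\varphi,\varphi')$.
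The function $b_\alpha$ decays exponentially in $|H|$ on any subset of $\frakS^{P_\alpha}\setminus\frakS_\alpha$ on which $h_\alpha$ is bounded below.
By (\ref{product}), $J$ is integrable on the complement of $\coprod Y_\alpha$, and $J_\alpha$ is integrable on $\{h_\alpha>T\}\setminus Y_\alpha$.
Next apply (\ref{approx}) to $\varphi$, and (\ref{bound}) to $\varphi_{P_\alpha}-\Phi_\alpha$, and do the same for $\varphi'$.
On $\frakS_\alpha$ this gives, for some $\delta'>0$,
\[
|\varphi-\Phi_\alpha|\ll e^{\la\rho+y,H\ra-\delta'|H|},\qquad|\varphi'-\Phi'_\alpha|\ll e^{\la\rho-y,H\ra-\delta'|H|},
\]
and likewise for derivatives.
Since $|\varphi|$ and $|\varphi'|$ are bounded by $(1+|H|)^Ne^{\la\rho\pm y,H\ra}$, the difference $J-J_\alpha$ is integrable on $Y_\alpha$.
So the right side of (\ref{parts}) equals
\[
O(\varepsilon)+\sum_\alpha\varepsilon\int_{h_\alpha>T}e^{-\varepsilon h_\alpha}J_\alpha\,dg,
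\]
where the integrals are taken in $A_GP_\alpha(F)\bs G$.

At a point $g=umk$ we have $X_ih_\alpha=\la e_\alpha,\mathrm{Ad}(k)X_i\ra$.
Hence $\sum_i(X_ih_\alpha)X_i$ acts on left $U_{P_\alpha}$-invariant functions as the left derivative along $e_\alpha$.
It sends $c_\alpha$ to $\dot c_\alpha+\la\rho,e_\alpha\ra c_\alpha$, and the terms with $\rho$ cancel in $J_\alpha$.
The last expression is therefore $O(\varepsilon)+e^{-\varepsilon T}\omega(c,c')$.
Now let $\varepsilon\to0$.
\end{proof}

\section{The structure of the space of automorphic forms}

We now state the main theorem in full and prove it by induction on the rank.

\subsection{Main theorem}

For $\psi\in\calA_P$, $z\in\fraka_{P,\bbC}$ and $P\subset S$, put
\[
E^S(\psi,z)(g)=\sum_{\gamma\in P(F)\bs S(F)}\psi_z(\gamma g),\qquad E=E^G.
\]
Let ${}_RW_P$ be the set of $w\in W$ with $w\Delta^P>0$ and $w^{-1}\Delta^R>0$.
Let $W(P,R)$ be the subset defined by $wM_Pw^{-1}=M_R$.
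For $w\in W(P,R)$, the intertwining operator is given by
\[
(M(w,z)\psi)_{wz}(g)=\int_{(U_R\cap wU_Pw^{-1})\bs U_R}\psi_z(w^{-1}ug)\,du .
\]
The series and the integral converge when $\re z$ is deep in the positive chamber, to an extent depending only on the growth of $\psi$ \cite[II.1.5, II.1.6]{MW}.

We assume the following facts only for \emph{cuspidal} $f\in\calA_Q^0$ (see \cite[IV.1.8--IV.1.11 and I.4]{MW}).
\begin{itemize}
\item The functions $E^P(f,\lambda)$ and $M(w,\lambda)f$ are meromorphic on $\fraka_{Q,\bbC}$, and $M(w'w,\lambda)=M(w',w\lambda)M(w,\lambda)$.
\item On a bounded open set, they become holomorphic after multiplication by a product of \emph{affine root functions} $\la\lambda,\beta\ra-a$. For $E^P$, only roots $\beta$ of $M_P$ are needed.
\item The resulting holomorphic families have moderate growth, locally uniformly in $\lambda$.
\end{itemize}

Let $\calE_P\subset\calA_P$ be the span of all Laurent coefficients of the series $E^P(f,\lambda)$ with $Q\subset P$ and $f$ cuspidal.
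Put $\calE=\calE_G$.
This is a $(\frakg,K)$-module containing the cusp forms.
The span of the Taylor coefficients of $qE^P(f,\cdot)$ at $\lambda_0$ does not depend on $q$.
Indeed, apply a linear functional to the coefficients, and use that formal power series form an integral domain.

The space $\calC_P$ is spanned by the functions $\partial(\psi_z)|_{z=z_0}$, where $\psi\in\calA_P^2$, $z_0\in i\fraka_P$, and $\partial$ is a differential operator in $z$ with constant coefficients.
We shall see in Proposition \ref{eis} and Lemma \ref{unitary} that the operators $M(w,z)\colon\calA_P^2\to\calA_R^2$ are holomorphic on $i\fraka_P$ and satisfy the functional equation.
So the formula
\[
w\cdot\bigl(\partial(\psi_z)|_{z=z_0}\bigr)=\partial\bigl((M(w,z)\psi)_{wz}\bigr)|_{z=z_0}
\]
defines maps $\calC_P\to\calC_R$ compatible with composition.
A family $(c_P)$ is \emph{$W$-invariant} if $w\cdot c_P=c_R$ for all $w\in W(P,R)$.
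The spaces $\calA^{\le r}$, $\calA^{<r}$ and $\calT^d$ are as in the introduction.

\begin{thm}\label{main}
Let $G$ be a covering group over a number field.
\begin{enumerate}
\item For $r>0$, the map $\varphi\mapsto(\varphi_{P(\nu)}[\nu])_\nu$ is an isomorphism from $\calA^{\le r}/\calA^{<r}$ onto the sum of the spaces $e^{\la\nu,H(\cdot)\ra}\calT_{P(\nu)}$, where $\nu$ is dominant and $|\nu|=r$.
\item For $d\ge1$, the map $\varphi\mapsto(\varphi_P[0])_P$ is an isomorphism from $\calT^d/\calT^{d-1}$ onto the space of $W$-invariant families in $\bigoplus_{\dim\fraka_P=d}\calC_P$.
\item We have $\calA=\calE$.
\end{enumerate}
\end{thm}

If $\Delta=\emptyset$, every form is cuspidal and there is nothing to prove.
From now on, we assume that $\Delta\neq\emptyset$ and that the theorem holds for all covering groups with fewer simple roots.
The map $\psi\mapsto(\psi^k)_{k\in K}$ identifies $\calA_P$ with the module induced from $M\cap K$ to $K$ by the automorphic forms on $A_G\bs M$.
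This identification respects Eisenstein series, and induction for compact groups is exact.
Hence
\begin{equation}\label{IH}
\calA_P=\calE_P\qquad\text{for all }P\ne G .
\end{equation}

\subsection{Eisenstein series}

Let $P\ne G$, and put $\xi_P=\rho_P/|\rho_P|$.
Thus $\xi_{P_\alpha}=e_\alpha$.
The next statement is a formal consequence of (\ref{IH}), and is proved in Appendix \ref{app}.

\begin{prop}\label{eis}
Let $\psi\in\calA_P$.
\begin{enumerate}
\item The functions $E(\psi,z)$ and $M(w,z)\psi$ are meromorphic on $\fraka_{P,\bbC}$. Their poles lie on hyperplanes transversal to $\xi_P$.
\item Let $\partial$ be a differential operator with constant coefficients and $z_0\in\fraka_{P,\bbC}$. Then all coefficients of the Laurent expansion
\[
(\partial E)(\psi,z_0+\zeta\xi_P)=\sum_jE_j\,\zeta^j,\qquad E_j=E_j(\psi,\partial,z_0),
\]
belong to $\calE$.
\item We have $M(w'w,z)=M(w',wz)M(w,z)$. The values $M(w,z)\psi$ lie in a finite-dimensional subspace of $\calA_R$, and in $\calA_R^2$ if $\psi\in\calA_P^2$.
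\end{enumerate}
\end{prop}

For $w\in{}_RW_P$, let $P_w\subset P$ be the parabolic subgroup with Levi subgroup $M_P\cap w^{-1}M_Rw$.

\begin{lem}\label{const}
Let $\Sigma\subset W(P,R)$, and let $\Psi$ be the coefficient of $\zeta^j$ in
\[
\sum_{w\in\Sigma}\partial\bigl((M(w,z)\psi)_{wz}\bigr)\big|_{z=z_0+\zeta\xi_P}.
\]
If $(R,\nu)$ is an exponent of $(E_j)_R-\Psi$, then $\nu=(w(\mu+\re z_0))_R$ for some $w\in{}_RW_P\setminus\Sigma$ and some exponent $(P_w,\mu)$ of $\psi$.
\end{lem}

\begin{proof}
In the range of convergence, the Bruhat decomposition gives
\[
E(\psi,z)_R=\sum_{w\in{}_RW_P}E^R(M(w,z)\psi_{P_w},wz).
\]
This is the computation of \cite[II.1.7]{MW}, without the use of cuspidality to discard terms (cf.~\cite[\S6]{BL}).
For $w\in W(P,R)$, the term is $(M(w,z)\psi)_{wz}$.

For $X\in\fraka_R$, let $L_X$ be the left derivative along $X$ minus $\la\rho,X\ra$.
The sum of the terms with $w\notin\Sigma$ is annihilated by
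\[
T(z)=\prod_{w\notin\Sigma}\prod_\lambda\bigl(L_X-\la w(\lambda+z),X\ra\bigr)^N.
\]
Here $\lambda$ runs through the complex exponents occurring in $\psi_{P_w}$, and $N$ does not depend on $z$.
This identity persists under meromorphic continuation.
Differentiating it and expanding in $\zeta$, we see that a power of $T(z_0)$ annihilates $(E_j)_R-\Psi$.
As $X$ is arbitrary, the lemma follows.
\end{proof}

For strictly dominant $y$, put
\[
\calB(y)=\calE\cap\bigcap_{\kappa\in\bbC}(\Omega-\kappa)\calA(y).
\]
This is a $\calZ$-stable subspace of $\calA(y)$.

\begin{lem}\label{divisible}
If $E_j\in\calA(y)$ for all $j$, then $E_0\in\calB(y)$.
\end{lem}

\begin{proof}
By (\ref{casimir}), the series $\sum_jE_j\zeta^j$ is annihilated by a finite product of operators $\Omega-\kappa_i(\zeta)$, where each $\kappa_i$ is a polynomial with leading term $\zeta^2$.
Let $\ell$ be a linear functional on $\calA(y)$ which vanishes on $(\Omega-\kappa)\calA(y)$.
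Then
\[
\prod_i(\kappa-\kappa_i(\zeta))\cdot\sum_j\ell(E_j)\zeta^j=0
\]
in $\bbC((\zeta))$.
Hence $\ell(E_0)=0$ for every such $\ell$, that is, $E_0\in(\Omega-\kappa)\calA(y)$.
\end{proof}

\begin{lem}\label{lift_nt}
Let $\nu\ne0$ be dominant, $P=P(\nu)$ and $\psi\in e^{\la\nu,H(\cdot)\ra}\calT_P$.
Put $E_j=E_j(\psi,1,0)$.
\begin{enumerate}
\item We have $s_\alpha(E_j)\le\nu_\alpha$ for all $\alpha$ and $j$.
\item We have $(E_0)_P[\nu]=\psi$. If $\nu'\ne\nu$ is dominant and $|\nu'|\ge|\nu|$, then $(E_0)_{P(\nu')}[\nu']=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w\in{}_RW_P$, and let $(P_w,\mu)$ be an exponent of $\psi$.
Then $\nu-\mu$ is a non-negative combination of $\Delta^P$, so $w\mu\le w\nu\le\nu$.
Lemma \ref{const} with $\Sigma=\emptyset$ gives (1).

Suppose that $\nu'$ is dominant, $R=P(\nu')$ and $(w\mu)_R=\nu'$. Then
\[
|\nu'|^2=\la w\mu,\nu'\ra\le\la w\nu,\nu'\ra\le|\nu||\nu'|.
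\]
If $|\nu'|\ge|\nu|$, this forces $w\nu=\nu'$.
Then $\nu'=\nu$, and $w$ lies in the Weyl group of $M_P$, so $w=1$.
Now (2) follows from Lemma \ref{const}, where we take $\Sigma=\{1\}$ if $R=P$.
\end{proof}

\begin{lem}\label{lift_t}
Let $\psi\in\calA_P^2$, $z_0\in i\fraka_P$ and $d=\dim\fraka_P$.
Then $E_j=E_j(\psi,\partial,z_0)$ lies in $\calT^d$.
If $\dim\fraka_R=d$, then $(E_j)_R[0]$ is the function $\Psi$ of Lemma \ref{const} for $\Sigma=W(P,R)$.
\end{lem}

\begin{proof}
Let $w\in{}_RW_P$, and let $(P_w,\mu)$ be an exponent of $\psi$.
Then $\mu$ is a non-positive combination of $\Delta^P$, so $w\mu\le0$.
Hence $E_j$ is tempered.

Suppose that $(w\mu)_R=0$.
For every $\alpha$ with $\mu_\alpha<0$, the positive root $w\alpha$ is then a root of $M_R$, so $\alpha\in\Delta^{P_w}$.
Since $\psi\in\calA_P^2$, this forces $P_w=P$, that is, $wM_Pw^{-1}\subset M_R$.
This is impossible if $\dim\fraka_R>d$, and it means $w\in W(P,R)$ if $\dim\fraka_R=d$.
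We conclude by Lemma \ref{const}.
\end{proof}

\subsection{Maass--Selberg relations}

We first consider maximal parabolic subgroups, in the notation of \S\ref{sec_green}.
For each $\alpha$, the union of the sets $W(P_\alpha,R)$ has exactly one element $w\ne1$, and $we_\alpha=-e_{\alpha'}$ for some $\alpha'\in\Delta$ \cite[I.1.7]{MW}.
The operators $M(w,ze_\alpha)$ combine to an operator $M(z)$ on $V$, with $z\in\bbC$.
It satisfies $M(-z)M(z)=1$, and it commutes with $\Omega$ by (\ref{casimir}).

Green's identity with $y=0$ applies to forms in $\calT^1$.
To see this, note more generally that an exponent $(Q,\mu)$ of $\varphi\in\calT^d$ has $\mu_\alpha=0$ for at most $d$ roots $\alpha\notin\Delta^Q$.
Otherwise we would have $\mu_R=0$ for some $R\supset Q$ with $\dim\fraka_R=d+1$.
It follows that $\calT^0=\calA^2$, and that
\begin{equation}\label{weak}
\varphi_P[0]\in\calC_P\qquad\text{if $\varphi\in\calT^d$ and $\dim\fraka_P=d$}.
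\end{equation}
Let $\calC=\bigoplus_\alpha\calC_{P_\alpha}$ be the space of $V$-valued exponential polynomials with imaginary exponents.
For $\varphi\in\calT^1$, put $c(\varphi)=(\varphi_{P_\alpha}[0])_\alpha\in\calC$.

\begin{lem}\label{unitary}
The operator $M(z)$ is holomorphic and isometric for $z\in i\bbR$.
For every $P$ and $w\in W(P,R)$, the operator $M(w,z)$ on $\calA_P^2$ is holomorphic on $i\fraka_P$.
\end{lem}

\begin{proof}
Let $\psi=(\psi_\alpha)\in V$ be an eigenvector of $\Omega$, and let $z\in i\bbR\setminus\{0\}$ avoid the poles.
Then $\varphi=\sum_\alpha E(\psi_\alpha,ze_\alpha)$ is an eigenfunction of $\Omega$ with real eigenvalue.
By Lemma \ref{lift_t}, it lies in $\calT^1$, and $c(\varphi)=e^{zt}\psi+e^{-zt}M(z)\psi$.
Proposition \ref{green} (2) gives
\[
0=\omega(c(\varphi),c(\varphi))=2z\bigl(\|\psi\|^2-\|M(z)\psi\|^2\bigr).
\]
So $M(z)\psi$ is bounded on $i\bbR$, and has no pole there.
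The eigenspaces of $\Omega$ are orthogonal, so $M(z)$ is isometric.

In general, $w$ is a product of elementary symmetries \cite[I.1.8]{MW}.
By the functional equation, we may assume that $w$ is one of them.
Then $P,R\subset S$ for some $S$ with $\dim\fraka_S=\dim\fraka_P-1$, and $w$ lies in the Weyl group of $L=M_S$.
The defining integrals show that
\begin{equation}\label{stages}
(M(w,z)\psi)(lk)=e^{\la\rho_S,H(l)\ra}\bigl(M^L(w,z^S)\psi^{k,L}\bigr)(l),\qquad l\in L,\ k\in K.
\end{equation}
Here $M^L$ is the intertwining operator of $L$, and $\psi^{k,L}(l)=e^{-\la\rho_S,H(l)\ra}\psi(lk)$.
So the first assertion, applied to $L$, gives the second.
\end{proof}

The Weyl action on $\calC$ is now defined.
It is the involution $\iota$ obtained by differentiating $\iota(e^{zt}\psi)=e^{-zt}M(z)\psi$ with respect to $z$, and it commutes with $\Omega$.
Let $\calC^\pm$ be its eigenspaces.

\begin{prop}\label{rank_one}
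We have $c(\calT^1)=\calC^+$.
\end{prop}

\begin{proof}
By Lemmas \ref{lift_t} and \ref{unitary}, the image contains $c+\iota c$ for all $c\in\calC$.
Hence it contains $\calC^+$, and it suffices to show that it meets $\calC^-$ trivially.
If not, the intersection contains an eigenvector $c\ne0$ of $\Omega$.
Its eigenvalue $\kappa$ is real by (\ref{casimir}).

Let $\calC_\kappa$ be the $\kappa$-eigenspace in $\calC$, and let $V_{\kappa'}$ be the $\kappa'$-eigenspace in $V$.
By (\ref{casimir}), $\calC_\kappa$ is the sum, over $\kappa'\ge\kappa$, of the spaces of all $V_{\kappa'}$-valued solutions of $\ddot u=(\kappa-\kappa')u$.
So $\omega$ is independent of $t$ and non-degenerate on $\calC_\kappa$.
We show that $c$ lies in its kernel.

First, every element of $\calC_\kappa\cap c(\calT^1)$ comes from an eigenfunction.
Indeed, it comes from a generalized $\kappa$-eigenfunction $\varphi$.
Then $\eta=(\Omega-\kappa)\varphi$ has $c(\eta)=0$, so $\eta\in\calA^2$, and hence $(\Omega-\kappa)\eta=0$.
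By Proposition \ref{green} (1), we have $(\eta,\eta)=(\varphi,(\Omega-\kappa)\eta)=0$.
Proposition \ref{green} (2) now gives $\omega(c,c')=0$ for all $c'\in\calC_\kappa\cap\calC^+$.

Second, we have
\begin{equation}\label{sign}
\omega(\iota a,\iota b)=-\omega(a,b),\qquad a,b\in\calC_\kappa .
\end{equation}
It is enough to check this for each $\kappa'$ separately.
For $\kappa'>\kappa$, it follows from Lemma \ref{unitary} and the formulas
\[
\omega(e^{zt}u,e^{zt}v)=2z(u,v),\qquad\omega(e^{zt}u,e^{-zt}v)=0\qquad(z\in i\bbR).
\]
For $\kappa'=\kappa$, write $a=u_0+tu_1$, $b=v_0+tv_1$ and $M(z)=M_0+zM_1+\cdots$.
Then $\omega(a,b)=(u_1,v_0)-(u_0,v_1)$ and $\iota a=M_0u_0+M_1u_1-tM_0u_1$. Hence
\[
\omega(\iota a,\iota b)=-\omega(a,b)+(M_1u_1,M_0v_1)-(M_0u_1,M_1v_1).
\]
The last two terms cancel, as we see by differentiating $(M(z)u_1,M(z)v_1)=(u_1,v_1)$ along $i\bbR$.

By (\ref{sign}), we also have $\omega(c,c')=0$ for $c'\in\calC_\kappa\cap\calC^-$.
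So $c=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We begin with the non-tempered forms.

\begin{proof}[Proof of Theorem \ref{main} (1)]
By definition, the kernel of the map on $\calA^{\le r}$ is $\calA^{<r}$.
By Lemma \ref{lift_nt}, the image contains the stated sum.
It remains to prove the opposite inclusion.

Let $(Q,\mu)$ be an exponent of $\varphi\in\calA^{\le r}$.
Let $\mu_+$ be the dominant vector nearest to $\mu$, and put $R=P(\mu_+)$.
Then $\mu_+-\mu$ is a non-negative combination of $\Delta^R$.
For $\alpha\notin\Delta^R$, we have $\la\mu,\alpha\ra\ge\la\mu_+,\alpha\ra>0$, so $\alpha\notin\Delta^Q$.
Thus $Q\subset R$ and $\mu_R=\mu_+$.
Hence $(R,\mu_+)$ is an exponent of $\varphi$, and $|\mu_+|\le r$.

Now suppose that $(Q,\mu)$ is an exponent of $\varphi_{P(\nu)}[\nu]$, where $\nu$ is dominant and $|\nu|=r$. Then
\[
r^2=\la\mu,\nu\ra\le\la\mu_+,\nu\ra\le r^2 .
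\]
So $\mu_+=\nu$ and $\mu\le\nu$.
This says that $\varphi_{P(\nu)}[\nu]\in e^{\la\nu,H(\cdot)\ra}\calT_{P(\nu)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
The map is defined by (\ref{weak}), and its kernel on $\calT^d$ is $\calT^{d-1}$.

Let $\varphi\in\calT^d$.
To prove $w\cdot\varphi_P[0]=\varphi_R[0]$, we may assume that $w$ is an elementary symmetry.
Take $S$ and $L$ as in the proof of Lemma \ref{unitary}.
Write $\varphi_S[0]=\sum_ju_j\varphi_j$, where the $u_j$ are linearly independent exponential polynomials on $\fraka_S$ and $\varphi_j\in\calA_S^0$.
The exponents of $\varphi_j$ are exponents of $\varphi$.
Hence each $\varphi_j^k$ belongs to the space $\calT^1$ of the group $L$.
Proposition \ref{rank_one} for $L$, together with (\ref{stages}), gives $w\cdot(\varphi_j)_P[0]=(\varphi_j)_R[0]$.
The action of $w$ commutes with multiplication by $u_j$, because $w$ fixes $\fraka_S$ and $M(w,z)$ depends only on $z^S$.
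Therefore the family $(\varphi_P[0])$ is $W$-invariant.

Conversely, let $(c_P)$ be $W$-invariant.
By Lemmas \ref{lift_t} and \ref{unitary}, for each $P$ there is a finite sum $\varphi^{(P)}\in\calT^d$ of forms $E_0(\psi,\partial,z_0)$ such that
\[
\varphi^{(P)}_R[0]=\sum_{w\in W(P,R)}w\cdot c_P=|W(P,R)|\,c_R\qquad(\dim\fraka_R=d).
\]
The number $n_P=\sum_R|W(P,R)|$ depends only on the association class of $P$.
Hence $\sum_Pn_P^{-1}\varphi^{(P)}$ is a preimage of $(c_P)$.
\end{proof}

The preimages constructed in these two proofs respect growth.

\begin{lem}\label{reduction}
For strictly dominant $y$, we have $\calA(y)=\calB(y)+\calA^2$.
\end{lem}

\begin{proof}
The preimages in the proof of (2) lie in $\calB(y)$ by Lemmas \ref{lift_t} and \ref{divisible}.
By induction on $d$, we get $\calT\subset\calB(y)+\calA^2$.

Both sides of the lemma are $\calZ$-stable.
So it suffices to treat $\varphi\in\calA(y)$ with a fixed generalized infinitesimal character $\chi$.
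For such forms $r=r(\varphi)$ takes only finitely many values, and we use induction on $r$.
If $r=0$, then $\varphi$ is tempered.

Let $r>0$, and let $\nu$ be dominant with $|\nu|=r$ and $\psi^{(\nu)}=\varphi_{P(\nu)}[\nu]\ne0$.
We have $\nu_\alpha<y_\alpha$ for $\alpha\notin\Delta^{P(\nu)}$, so $\nu<y$ by Lemma \ref{cone}.
By Theorem \ref{main} (1) and Lemmas \ref{lift_nt} and \ref{divisible}, the form $E_0(\psi^{(\nu)},1,0)$ lies in $\calB(y)$, and
\[
\varphi-\sum_\nu E_0(\psi^{(\nu)},1,0)\in\calA(y)\cap\calA^{<r}.
\]
We take $\chi$-components and apply the induction hypothesis.
\end{proof}

We can now treat the square-integrable forms.

\begin{proof}[Proof of Theorem \ref{main} (3)]
By Lemma \ref{reduction}, it suffices to prove $\calA^2\subset\calE$.
Suppose that this fails.
Decomposing $\calA^2$ by $K$-types and infinitesimal characters, we find $0\ne\varphi\in\calA^2$ orthogonal to $\calE\cap\calA^2$, with $\Omega\varphi=\kappa\varphi$ and $\kappa\in\bbR$.
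The form $\varphi$ is not cuspidal.
So the numbers $s_\beta(\varphi)$ are negative, and they are not all $-\infty$.
By rescaling a generic strictly dominant vector, we obtain a strictly dominant $y$ and a root $\alpha$ with
\[
s_\alpha(\varphi)=-y_\alpha,\qquad s_\beta(\varphi)<-y_\beta\quad(\beta\ne\alpha).
\]
By Proposition \ref{green} (1), the pairing $(\eta,\varphi)$ is defined for $\eta\in\calA(y)$, and it vanishes on $(\Omega-\kappa)\calA(y)$.
In particular, it vanishes on $\calB(y)$.
Since $\calB(y)\subset\calE$, Lemma \ref{reduction} gives $\calE\cap\calA(y)=\calB(y)+(\calE\cap\calA^2)$.
Therefore
\begin{equation}\label{orth}
(\eta,\varphi)=0\qquad\text{for all }\eta\in\calE\cap\calA(y).
\end{equation}
We construct a form $\eta$ which violates (\ref{orth}).

Put $P=P_\alpha$, and write $y_P=\sigma e_\alpha$ with $\sigma>0$.
If $(Q,\mu)$ is an exponent of $\varphi_P[-y_P]$ and $\beta\in\Delta^P\setminus\Delta^Q$, then Lemma \ref{cone} gives
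\[
(\mu+y_P)_\beta<-y_\beta+(y_P)_\beta=-(y^P)_\beta<0 .
\]
So $\varphi_P[-y_P]$ is a non-zero exponential polynomial in $t=h_\alpha$ with values in $\calA_P^2$.
By (\ref{casimir}), its component in the $\kappa'$-eigenspace of $\calA_P^2$ satisfies $\ddot u=(\kappa-\kappa')u$.
Here $\kappa-\kappa'$ is real, while the exponents of $u$ have real part $-\sigma\ne0$.
It follows that
\[
\varphi_P[-y_P]=e^{-\sigma t}\psi,\qquad0\ne\psi\in\calA_P^2,\qquad\Omega\psi=(\kappa-\sigma^2)\psi .
\]

Expand $E(\psi,(\sigma+\zeta)e_\alpha)=\sum_jE_j\zeta^j$.
Let $w\in{}_{P_\beta}W_P$, and let $(P_w,\mu)$ be an exponent of $\psi$.
Since $w\mu\le0$, we have
\[
(w(\mu+y_P))_\beta\le(wy_P)_\beta\le(y_P)_\beta\le y_\beta .
\]
The last inequality is strict if $\beta\ne\alpha$.
The middle one is strict if $\beta=\alpha$ and $w\ne1$.
By Lemma \ref{const}, we have $s_\beta(E_j)<y_\beta$ for $\beta\ne\alpha$, and $s_\alpha(E_j)\le y_\alpha$.
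Moreover, $(E_j)_P[y_P]$ is the coefficient of $\zeta^j$ in $e^{(\sigma+\zeta)t}\psi$.
In particular,
\[
E_j\in\calA(y)\quad(j<0),\qquad(E_0)_P[y_P]=e^{\sigma t}\psi .
\]
The eigenvalue of $\Omega$ on this Eisenstein series is $\kappa+2\sigma\zeta+\zeta^2$. Hence
\[
\eta=(\Omega-\kappa)E_0=2\sigma E_{-1}+E_{-2}\in\calE\cap\calA(y).
\]
The pair $(E_0,\varphi)$ satisfies the hypotheses of Proposition \ref{green} (2), and we obtain
\[
(\eta,\varphi)=\omega(e^{\sigma t}\psi,e^{-\sigma t}\psi)=2\sigma\|\psi\|^2\ne0 .
\]
This contradicts (\ref{orth}).
\end{proof}

The induction is complete, and Theorems \ref{intro_main}, \ref{intro_nt} and \ref{intro_t} follow.

\subsection{Proof of Corollary \ref{intro_cor}}

Let $\widehat G$ be the completion of $\bfG(F)$ with respect to all arithmetic subgroups.
By strong approximation, it maps onto the group of finite adelic points of $\bfG$.
Under our hypotheses the kernel is central, by Raghunathan \cite{Ra1,Ra2}, and it is finite \cite{PR}.
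Hence $G=G_\infty\times\widehat G$ is a covering group.

The closure $\widehat\Gamma$ of $\Gamma$ in $\widehat G$ is compact and open, and $G(F)\bs G/\widehat\Gamma=\Gamma\bs G_\infty$.
So an automorphic form for $\Gamma$ is an automorphic form on $G$.
We apply Theorem \ref{intro_main} to it and average the resulting identity over $\widehat\Gamma$.
Consider the average of a cuspidal Eisenstein series attached to $Q$, restricted to $G_\infty$.
Splitting the sum according to the finite set $Q(F)\bs G(F)/\Gamma$, we write it as a finite combination of cuspidal Eisenstein series for $\Gamma$, with coefficients entire in $\lambda$.
The corollary follows. \qed

\appendix
\section{Eisenstein series induced from arbitrary forms}\label{app}

Here we deduce Proposition \ref{eis} from (\ref{IH}) and the cuspidal theory.
For linear groups, the meromorphic continuation and the functional equation are proved by another method in \cite{BL}.

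By (\ref{IH}) and linearity, we may assume that
\[
\psi=D\bigl(q(\lambda)E^P(f,\lambda)\bigr)\big|_{\lambda=\lambda_0}.
\]
Here $f\in\calA_Q^0$ is cuspidal, $Q\subset P$, $D$ is a differential operator with constant coefficients, and $q$ is a product of affine root functions of $M_P$.
The span of the Taylor coefficients does not depend on $q$.
So we may multiply $q$ by further such factors, at the cost of changing $D$.

Let $B\subset\fraka_{Q,\bbC}$ be a ball which contains $\lambda_0$ and meets the domain of convergence of $E^P(f,\cdot)$.
We may assume that $qE^P(f,\cdot)$ is holomorphic on $B$, with moderate growth uniformly on $B$.
Let $\re z$ be deep in the positive chamber.
Then we may apply $E(\cdot,z)$ and $M(w,z)$ to this family, and the results are holomorphic on $B$.
Where $E^P(f,\lambda)$ converges, Fubini's theorem identifies them with $q(\lambda)E(f,\lambda+z)$ and $q(\lambda)E^R(M(w,\lambda+z)f,w\lambda)$.
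By analytic continuation this holds on all of $B$. Hence
\begin{align}
E(\psi,z)&=D\bigl(q(\lambda)E(f,\lambda+z)\bigr)\big|_{\lambda=\lambda_0},\label{A1}\\
M(w,z)\psi&=D\bigl(q(\lambda)E^R(M(w,\lambda+z)f,w\lambda)\bigr)\big|_{\lambda=\lambda_0}.\label{A2}
\end{align}

Now let $z$ vary in an arbitrarily large ball.
The poles of the functions inside $D$ are removed by a product of affine root functions of $\lambda+z$.
The factors which belong to roots of $M_P$ do not depend on $z$, and we absorb them into $q$.
Let $p$ be the product of the remaining factors.
Each of them belongs to a root $\beta$ with $\la\xi_P,\beta\ra\ne0$.

By the Leibniz rule, the right side of (\ref{A1}) is a finite sum
\[
\sum_ir_i(z)\,D_i\bigl(pqE(f,\cdot)\bigr)(\lambda_0+z).
\]
Here $D_i$ has constant coefficients, and $r_i$ is a rational function whose denominator is a power of $p(\lambda_0+z)$.
The right side of (\ref{A2}) has a similar form.
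This proves (1).
Differentiate the sum in $z$ and restrict it to the line $z_0+\zeta\xi_P$.
Each Laurent coefficient is then a finite combination of Taylor coefficients of $pqE(f,\cdot)$ at $\lambda_0+z_0$.
This proves (2).

Apply $M(w',z')$ to (\ref{A2}), with $w'\in W(R,R')$ and $\re z'$ deep in the positive chamber.
The same argument gives
\[
M(w',z')M(w,z)\psi=D\bigl(q(\lambda)E^{R'}(M(w',w\lambda+z')M(w,\lambda+z)f,w'w\lambda)\bigr)\big|_{\lambda=\lambda_0}.
\]
Both sides are meromorphic, and each polar hyperplane involves only one of the variables $z$ and $z'$.
So we may set $z'=wz$, and the functional equation follows from the cuspidal one.

Finally, consider the intertwining integral in the range of convergence.
It commutes with $K$ and with constant terms, and it carries the left action of the center of the enveloping algebra of $M_P$ to that of $M_R$.
By Harish-Chandra's finiteness theorem, $M(w,z)\psi$ stays in a fixed finite-dimensional subspace of $\calA_R$.
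Its exponents are $w$-translates of exponents of $\psi$, and it lies in $\calA_R^0$ if $\psi\in\calA_P^0$.
So this subspace can be taken inside $\calA_R^2$ if $\psi\in\calA_P^2$.
The meromorphic continuation takes values in the same subspace, which proves (3). \qed

\end{document}
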